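\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Bh}{{\mathcal B}}
\newcommand{\Ch}{{\mathcal C}}
\newcommand{\Eh}{{\mathcal E}}
\newcommand{\Fh}{{\mathcal F}}
\newcommand{\Gh}{{\mathcal G}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Kh}{{\mathcal K}}
\newcommand{\Mh}{{\mathcal M}}
\newcommand{\Zh}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\da}{\dim_{\mathrm{ab}}}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\El}{El}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\bn}{\par\medskip\refstepcounter{para}\noindent\thepara\ }
\newenvironment{stmt}[1]{\noindent{\sc #1:}\ \itshape}{\par}
\newenvironment{plain}[1]{\noindent{\sc #1:}\ }{\par}
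\newenvironment{nproof}{\par\smallskip\noindent{\sc Proof:}\ }{\mbox{}\hfill\rule[-.2ex]{.25em}{1.8ex}\par}

\begin{document}

\title{Nuclear dimension and commutative subquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The abelian dimension of a separable $C^{*}$-algebra is the supremum of the covering dimensions of the compact spaces $X$ for which $\Ch(X)$ is a quotient of a hereditary subalgebra. We prove that the nuclear dimension, whenever it is finite, lies between the abelian dimension and the abelian dimension plus two. It follows that the sum, product and fibre theorems of classical dimension theory hold for nuclear dimension up to an additive error of two, independently of the length of the composition series or the number of tensor factors. It also follows that the Cuntz semigroup determines a finite nuclear dimension to within two.
\end{abstract}

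\maketitle

\setcounter{section}{-1}

\section{Introduction}

By the structure theorem of Winter and Zacharias \cite{WZ09}, a completely positive (c.p.) map of order zero is a $*$-homomorphism multiplied by a commuting weight. Such a map can therefore play the role of one colour in a noncommutative partition of unity, and the nuclear dimension of \cite{WZ10} counts how many colours are needed. One has $\dn A\le n$ if the identity map of $A$ is a point-norm limit of compositions $A\to F^{(0)}\oplus\dots\oplus F^{(n)}\to A$, where the $F^{(j)}$ are finite-dimensional, the first map is completely positive and contractive (c.p.c.), and the second is c.p.c.\ order zero on each $F^{(j)}$.

This invariant is well understood at two extremes. For commutative and, more generally, subhomogeneous algebras it is the covering dimension of spaces of irreducible representations \cite{KW,Win04}. For simple algebras it only takes the values $0$, $1$ and $\infty$ \cite{Win12,Tik,CETWW,CE}, and this trichotomy was recently extended in \cite{O1} to all separable algebras without elementary subquotients. One is led to ask whether commutative subquotients are the \emph{only} source of the values $2,3,4,\dots$. A special case is \cite[Problem~LXXXI]{STW}, which asks whether the trichotomy persists when these subquotients are at most one-dimensional.

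Between the two extremes, even the basic formulas of dimension theory have been missing. For an ideal $I\subset A$ and for tensor products, the best general estimates have remained those of \cite{WZ10}:
\begin{gather}
\dn A\le \dn I+\dn A/I+1, \label{wz-ext}\\
\dn (A\otimes B)+1\le(\dn A+1)(\dn B+1). \label{wz-ten}
\end{gather}
The commutative case suggests a maximum in \eqref{wz-ext} (this is \cite[Problem~LXXXII]{STW}) and a sum in \eqref{wz-ten} (see the introduction of \cite{BW}). Better bounds are known for particular extensions, starting with the Toeplitz algebra \cite{BW,GT}. The strongest results of this kind are due to Evington, Faurot and Schafhauser \cite{EFS}. They come within one of the maximum for full extensions with stable ideal, under a faithfulness condition on the approximations of the quotient.

Here we show that commutative subquotients account for all of the nuclear dimension except for at most two colours. Let $\da A$ be the supremum of $\dim X$ over all compact spaces $X$ such that $\Ch(X)$ is a quotient of a hereditary subalgebra of $A$, where $\dim\emptyset=-1$. Theorem~\ref{main} says that every separable $C^{*}$-algebra of finite nuclear dimension satisfies
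\[
\da A\ \le\ \dn A\ \le\ \da A+2 .
\]
Nothing is assumed about the ideal structure. In particular, the irreducible representations whose images contain the compact operators, and those whose images do not, may both be dense in the spectrum.

Since $\da$ obeys the classical formulas, any finite bound on nuclear dimension can now be improved to a nearly optimal one. We obtain the bound $\max(\dn I,\dn A/I)+2$ for arbitrary separable extensions, and the analogous bound, with the same constant, for transfinite composition series. The nuclear dimension of a tensor product exceeds the sum of the dimensions of the factors by at most two, and there is a similar estimate for $\Ch(Y)$-algebras. In the situation of \cite[Problem~LXXXI]{STW} the only possible values are $0,1,2,3$ and $\infty$. We have not been able to remove the constant, so the exact forms of these problems remain open.

The proof writes the unit, in the central sequence algebra, as the sum of a part with $\da A+1$ colours and a part which supports an order zero map from the Jiang--Su algebra $\Zh$. It uses results from the two recent preprints \cite{O1,O2}, which are stated in \ref{cited}. The first part is assembled from many commutative subquotients, at increasingly fine scales, without adding colours. The merging lemma behind this is modelled on the saturated unions of Bell and Dranishnikov \cite{BD}, and the idea of using Lin's theorem for such a purpose is taken from Brake and Winter \cite{BW}. To handle the second part we localize an argument from \cite{WZ10,RT,O1} which excludes characters of the central sequence algebra. The main difficulty is that the elements which exclude characters need not commute with the cut-off between the two parts. We overcome it by spreading the cut-off over many scales, so that no single scale has much influence on it.

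Section~\ref{prelim} collects background and introduces the abelian dimension. In Section~\ref{steps} we construct partial colourings which can be continued at finer scales. The theorem is proved in Section~\ref{main-section}, and Section~\ref{consequences} contains the applications.

\section{Abelian dimension and order zero maps}
\label{prelim}

We begin by fixing notation, listing the results we rely on, and making some elementary observations.

\bn
\begin{plain}{Notation}
We write $B_{\infty}=\ell^{\infty}(B)/c_{0}(B)$, and $(x_{i})$ for a sequence representing $x\in B_{\infty}$. For $b\ge0$, $\her(b)$ is the hereditary subalgebra generated by $b$. Finite subsets of $C^{*}$-algebras always consist of contractions. For a finite tuple $t=(t_{p})$ we set
\[
Q(t):=\sum_{p}(t_{p}^{*}t_{p}+t_{p}t_{p}^{*}).
\]
An element $v$ is square-zero if $v^{2}=0$.

We freely use the structure theorem $\varphi=\varphi(1)\pi_{\varphi}$ for order zero maps, their correspondence with $*$-homomorphisms on cones, and their functional calculus $f(\varphi)$; see \cite{WZ09}. A c.p.\ map on a unital algebra has order zero iff $\varphi(a)\varphi(b)=\varphi(1)\varphi(ab)$ for all $a,b$. C.p.c.\ order zero maps with finite-dimensional domain lift along quotient maps \cite{Lor,KW}, and c.p.c.\ maps with separable nuclear domain have c.p.c.\ lifts by the Choi--Effros theorem. Nuclear dimension is a stable invariant, and it does not increase under passing to hereditary subalgebras, quotients and inductive limits \cite[Section~2]{WZ10}. For classical dimension theory we refer to \cite{HW}.
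\end{plain}

\bn
\label{cited}
The deeper results we need are the following. Statement (ii) answers a question from \cite{KR}.

\smallskip
\begin{stmt}{Theorem}
\begin{enumerate}
\item[(i)] {\rm\cite{O1}} If $B$ is separable and nuclear, then $\dn(B\otimes\Zh)\le1$. If moreover $\dn B<\infty$ and no ideal of $B$ has a nonzero elementary quotient, then $\dn B\le 1$.
\item[(ii)] {\rm\cite{O2}} A unital separable $C^{*}$-algebra $B$ is $\Zh$-stable if its central sequence algebra $B_{\omega}\cap B'$ has no characters.
\item[(iii)] {\rm\cite{Lin}} If the $F_{i}$ are finite-dimensional, then any two commuting self-adjoint elements of $\prod F_{i}/\bigoplus F_{i}$ have commuting self-adjoint lifts.
\item[(iv)] {\rm(Voiculescu; see \cite{Arv77})} Let $\Hh,\Hh'$ be separable Hilbert spaces, $B\subset\Bh(\Hh)$ a separable unital $C^{*}$-algebra, and $\rho:B\to\Bh(\Hh')$ a unital c.p.\ map vanishing on $B\cap\Kh(\Hh)$. Then there are isometries $V_{r}:\Hh'\to\Hh$ such that, for each $b\in B$, the operators $V_{r}^{*}bV_{r}-\rho(b)$ are compact and tend to zero.
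\end{enumerate}
\end{stmt}

\bn
\begin{stmt}{Definition}
Let $A$ be a separable $C^{*}$-algebra. Its abelian dimension $\da A$ is the supremum of $\dim X$ over all compact spaces $X$ such that $\Ch(X)$ is a quotient of a hereditary subalgebra of $A$.
\end{stmt}

\smallskip
Clearly $\da A\le\dn A$. Let $\El(A)\subset\Prim(A)$ be the set of kernels of irreducible representations whose images contain the compact operators. For $b\in A_{+}$ and $\eta>0$, let $X(b,\eta)$ be the compact space of those characters $\chi$ of $\her(b)$ with $\chi(b)\ge\eta$. These correspond to the irreducible representations of $A$ in which $b$ has rank one and norm at least $\eta$.

\bn
\label{ab}
\begin{stmt}{Proposition}
Let $A$ be separable.
\begin{enumerate}
\item[(i)] $\El(A)$ is a countable union of sets $X(b,\eta)$, each of which is locally closed in $\Prim(A)$.
\item[(ii)] $\da A$ is the supremum of $\dim X$ over the compact Hausdorff subspaces $X\subset\El(A)$. If $\El(A)$ is covered by countably many locally closed sets, it suffices to consider those $X$ which lie in one of them.
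\end{enumerate}
In particular $\da (A\otimes\Kh)=\da A$, and $\da A=\max(\da I,\da A/I)$ for every ideal $I$.
\end{stmt}

\begin{nproof}
If $\Ch(X)$ is a quotient of a hereditary subalgebra $B$, then $X$ is closed in $\Prim(B)$, which is open in $\Prim(A)$, and $X\subset\El(A)$. Suppose $\pi$ is irreducible and $\pi(A)$ contains the compacts. Any dense set of positive contractions contains an $a$ such that $\pi(a)$ is within $1/4$ of a rank one projection, and then $\ker\pi\in X((a-1/2)_{+},1/4)$. This proves (i).

A compact Hausdorff subspace $X$ of $\Prim(A)$ is metrizable, so its intersection with a locally closed set is $\sigma$-compact. Thus (ii) follows from (i) and the countable sum theorem.
\end{nproof}

\bn
\label{patch}
\begin{stmt}{Definition}
A patch in $B$ is the image of a c.p.c.\ order zero map $\varphi:F\to B$ with $F$ finite-dimensional. A patch in $B_{\infty}$ is the set of classes of bounded sequences $(b_{i})$ with $b_{i}\in E_{i}$, for a given sequence of patches $E_{i}$ in $B$.
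\end{stmt}

\smallskip
By discarding and rescaling, we may assume that $\varphi$ has norm one on every matrix summand of $F$. Evaluation at the point $1$ of the cone then gives a $*$-homomorphism $\ev:C^{*}(\varphi(F))\to F$ with $\ev\circ\varphi=\mathrm{id}_{F}$. Consequently a patch in $B_{\infty}$ is the image of an isometric order zero map $\varphi:\prod F_{i}/\bigoplus F_{i}\to B_{\infty}$, which again has a multiplicative left inverse $\ev$. Every c.p.c.\ map $\theta$ with values in this patch factors as $\theta=\varphi\psi$ with $\psi=\ev\circ\,\theta$ c.p.c., and $\psi$ has order zero if $\theta$ has.

\bn
\label{basic}
The next lemma is essentially known; cf.\ \cite[Sections~3 and 4]{WZ10} and \cite{RT}.

\smallskip
\begin{stmt}{Lemma}
Let $B$ be separable with $\dn B\le m$, and let $\eps>0$.
\begin{enumerate}
\item[(i)] Let $B$ be unital and $\Fh\subset B$ finite. There are finite-dimensional algebras $F_{0},\dots,F_{m}$, c.p.c.\ maps $\psi_{j}:B\to F_{j}$ and c.p.c.\ order zero maps $\varphi_{j}:F_{j}\to B$ such that, with $k_{j}:=\varphi_{j}\psi_{j}(1)$, we have $\|1-\sum_j k_{j}\|<\eps$, and both $k_{j}a$ and $ak_{j}$ are within $\eps$ of $\varphi_{j}\psi_{j}(a)$ for $a\in\Fh$.
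\item[(ii)] If $B$ has no characters and $e\in B$ is a positive contraction, there is a $(2m+2)$-tuple $t$ of square-zero contractions in $B$ with $e\le Q(t)+\eps$.
\end{enumerate}
\end{stmt}

\begin{nproof}
A sequence of approximations gives c.p.c.\ maps $\theta_{0},\dots,\theta_{m}:B\to B_{\infty}$ with values in patches, whose sum is the inclusion. By Arveson's Radon--Nikodym theorem \cite[Theorem~1.4.2]{Arv69}, in a faithful representation of $B_{\infty}$ each $\theta_{j}$ is multiplication by a positive operator commuting with $B$. This implies (i).

It also shows that $\theta_{j}$ has order zero, hence so has the map $\psi_{j}$ in the factorization $\theta_{j}=\varphi_{j}\psi_{j}$ of \ref{patch}. If $B$ has no characters, every order zero map from $B$ to a commutative algebra vanishes, so the one-dimensional summands may be discarded from the approximations. Thus $e\le\sum_{j}\varphi_{j}(1)+\eps$ for c.p.c.\ order zero maps $\varphi_{j}:F_{j}\to B$, where $F_{j}$ is finite-dimensional without characters. Each $F_{j}$ contains square-zero partial isometries $v_{1},v_{2}$ with $Q(v)\ge1$. The elements $\varphi_{j}^{1/2}(v_{p})$ form the required tuple.
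\end{nproof}

\bn
\label{glue}
\begin{stmt}{Lemma}
Let $\Theta_{1},\dots,\Theta_{L}$ be c.p.c.\ order zero maps on $\Zh$ with commuting images, and let $B$ be the $C^{*}$-algebra generated by these images. For every positive contraction $u\in C^{*}(\Theta_{1}(1),\dots,\Theta_{L}(1))$ there is a c.p.c.\ order zero map $\Theta:\Zh\to B$ with $\Theta(1)=u$.
\end{stmt}

\begin{nproof}
$B$ is the sum of the ideals generated by the $\Theta_{l}(\Zh)$, and each of these is a quotient of an algebra of the form $\Ch_{0}((0,1])\otimes\Zh\otimes D$. Since $\Zh$-stability passes to quotients and extensions \cite{TW}, $B$ is $\Zh$-stable. So there is a unital $*$-homomorphism $\Zh\to\Mh(B)$, which we multiply by the central element $u$.
\end{nproof}

\section{Partial colourings}
\label{steps}

The aim of this section is to colour a neighbourhood of a commutative subquotient in such a way that any finer colouring can be added later without using new colours.

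\bn
\label{standing}
\begin{plain}{Notation}
Up to and including \ref{decomposition}, $A$ is the unitization of $A_{0}\otimes\Kh$, where $A_{0}$ is separable with finite nuclear dimension. We set
\[
m:=\dn A<\infty,\qquad n:=\da A=\max(\da A_{0},0),\qquad C:=A_{\infty}\cap A'.
\]
\end{plain}

\bn
\label{merge}
The following lemma merges a colour $h$ with a much finer colour $T$.

\smallskip
\begin{stmt}{Lemma}
Let $S\subset A_{\infty}$ be a unital $C^{*}$-subalgebra, $F$ finite-dimensional, $\varphi:F\to S$ c.p.c.\ order zero and $h:=\varphi(1)$. Let $y\in S\cap\varphi(F)'$ and $g,T\in A_{\infty}\cap S'$ be positive contractions, and suppose that $TS$ lies in a patch. Then for $0<\delta<1$ there is a patch $E$ in $A_{\infty}$ such that
\[
\dist\big((hg+yT)b,\,E\big)\le7\delta^{1/3}
\]
whenever $b\in S$ and $\hat b\in F$ are contractions for which $bh-\varphi(\hat b)$, $hb-\varphi(\hat b)$ and $[y,b]$ have norm at most $\delta$.
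\end{stmt}

\begin{nproof}
Set $\eta:=\delta^{1/3}$. By \ref{patch} we have $Ta=\varphi'\psi(a)$ for $a\in S$, with c.p.c.\ order zero maps $\psi:S\to F'=\prod F_{i}'/\bigoplus F_{i}'$ and $\varphi'=(\varphi_{i}'):F'\to A_{\infty}$. Since $\varphi'(\psi(a')c)=Ta'\pi_{\varphi'}(c)$,
\begin{equation}
\label{module}
a\,\varphi'(\psi(a')c)=\varphi'(\psi(aa')c)\qquad\mbox{for }a,a'\in S,\ c\in F'.
\end{equation}
Put $s:=\psi(y)$ and $\chi:=\psi(y\varphi(\,\cdot\,))$. Then $\chi:F\to F'$ has order zero, and its image commutes with $s$.

Let $e^{\lambda}_{kl}$ be matrix units for $F$. By \ref{cited}(iii) there are projections $p_{\lambda}\in F'$ commuting with $s$ and $\chi(e_{11}^{\lambda})$ such that $p_{\lambda}\chi(e^{\lambda}_{11})\ge\eta^{2}p_{\lambda}$ and $(1-p_{\lambda})\chi(e^{\lambda}_{11})\le\eta^{2}$. Take a positive $f\in\Ch_{0}((0,1])$ equal to $1$ on $[\eta^{2},1]$ and set
\[
\sigma(e^{\lambda}_{kl}):=f(\chi)(e^{\lambda}_{k1})\,p_{\lambda}\,f(\chi)(e^{\lambda}_{1l}),\qquad p:=\sigma(1).
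\]
Then $\sigma:F\to F'$ is a $*$-homomorphism whose image commutes with $s$ and $\chi(1)$, and
\[
\chi(c)p=p\chi(c)=\chi(1)\sigma(c),\qquad p\chi(1)\ge\eta^{2}p,\qquad(1-p)\chi(1)\le\eta^{2}.
\]
Using \ref{cited}(iii) in $(1-p)F'(1-p)$, write $1-p=q+r$ with projections $q,r$ which commute with $s$ and $\chi(1)$ and satisfy $qs\ge\eta q$ and $rs\le\eta$.

Define a c.p.\ map $\Phi:F\to A_{\infty}$ by
\[
\Phi(c):=g\,(\varphi-\eta)_{+}(c)+\varphi'(s\sigma(c)).
\]
By \eqref{module}, $\varphi(c)\varphi'(s\sigma(c'))=\varphi'(\chi(1)\sigma(cc'))$. Since $(\varphi-\eta)_{+}(c)$ is $\varphi(c)$ multiplied by a continuous function of $h$, each of the four terms of $\Phi(c)\Phi(c')$ depends only on $cc'$. So $\Phi$ has order zero. Next, $q\chi(1)\le\eta qs$, whence $q$ annihilates $(\chi(1)-\eta s)_{+}=\psi((h-\eta)_{+}y)$. As $q\in s\,qF'q$, \eqref{module} gives $(h-\eta)_{+}\varphi'(q)=0$, and therefore $\Phi(1)\varphi'(q)=0$.

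It follows that $\Phi(F)+\varphi'(qF'q)$ lies in a patch $E$. Indeed, lift $q$ to projections $q_{i}$, and let $\tau_{i}\to0$ so slowly that the sequence $d_{i}:=(1-\varphi_{i}'(q_{i})/\tau_{i})_{+}$ represents a unit for $\Phi(F)$. Then $\Phi/2$ lifts to c.p.c.\ order zero maps $F\to\her(d_{i})$, and these are orthogonal to the restrictions of $(\varphi_{i}'-\tau_{i})_{+}$ to $q_{i}F_{i}'q_{i}$.

Let $b,\hat b$ be as in the statement. Both $\psi(yb)\chi(1)=\psi(1)\psi(ybhy)$ and $\chi(1)\psi(yb)=\psi(1)\psi(y^{2}hb)$ are within $\delta$ of $s\chi(\hat b)$. Hence $\psi(yb)p$ and $p\psi(yb)$ are within $\delta/\eta^{2}=\eta$ of $s\sigma(\hat b)$. Moreover $\|r\psi(yb)\|\le\|rs\|\le\eta$ and $\|\psi(yb)r\|\le\eta+\delta$. Altogether,
\[
\|\psi(yb)-s\sigma(\hat b)-q\psi(yb)q\|\le4\eta+\delta .
\]
Since also $\|ghb-g(\varphi-\eta)_{+}(\hat b)\|\le\eta+\delta$, the element $(hg+yT)b=ghb+\varphi'\psi(yb)$ is within $7\eta$ of $\Phi(\hat b)+\varphi'(q\psi(yb)q)\in E$.
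\end{nproof}

\bn
\label{step}
For $\Fh\subset A$ finite and $\eps>0$, let $\Col(\Fh,\eps)$ be the set of all $k\in A$ for which there are $k_{0},\dots,k_{n}\in A_{+}$ and patches $E_{0},\dots,E_{n}$ in $A$ with
\[
\Big\|k-\sum_{j}k_{j}\Big\|<\eps,\qquad\|[k_{j},a]\|<\eps,\qquad\dist(k_{j}a,E_{j})<\eps\qquad\mbox{for }a\in\Fh .
\]

\begin{stmt}{Definition}
A pair $(x,y)$ in $A$ is an $(\Fh,\eps)$-step if there are a finite set $\Gh\subset A$ and $\delta>0$ such that
\[
xg+yT\in\Col(\Fh,\eps)
\]
for all positive contractions $g,T\in A$ with $T\in\Col(\Gh,\delta)$ and $\|[g,a]\|<\delta$ for $a\in\Gh$.

A step is a pair $x,y\in C_{+}$ with $x+y\le1$ such that, for every $(\Fh,\eps)$, the pair $(x_{i},y_{i})$ is an $(\Fh,\eps)$-step for all large $i$. Its gap is $u:=1-x-y$.

A $\Zh$-step $(x,y,\Theta)$ is a step together with a c.p.c.\ order zero map $\Theta:\Zh\to C\cap\{y\}'$ such that $\Theta(1)=u$.
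\end{stmt}

\smallskip
One should think of $x$ as the part which has been coloured, and of $y$ as the part handed on to finer scales. In a $\Zh$-step, $x$, $y$ and $u$ commute. The definition does not depend on the representing sequences, and it is preserved by passing to subsequences.

It is also compatible with \emph{diagonal arguments}, in the following sense. Let finite sets $\Fh_{r}$ increase to a dense subset of the unit ball of $A$. Suppose that for each $r$ we have a step, together with finitely many elements of $A_{\infty}$ and c.p.c.\ maps $\Zh\to A_{\infty}$, subject to finitely many norm estimates. Lift these data, and choose an index $i(r)$ at which the lifts satisfy the estimates up to $1/r$ and give an $(\Fh_{r},1/r)$-step commuting with $\Fh_{r}$ up to $1/r$. The resulting sequence, indexed by $r$, is again a step.

\bn
\label{operations}
\begin{stmt}{Lemma}
\begin{enumerate}
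\item[(i)] If $(x,y)$ is a step, then $x=k_{0}+\dots+k_{n}$, where $k_{j}\in C_{+}$ and each $k_{j}A$ lies in a patch.
\item[(ii)] If $(x,y,\Theta)$ is a $\Zh$-step and $0\le\kappa\le1$, then $(\kappa x,\,y+(1-\kappa)x,\,\Theta)$ is a $\Zh$-step.
\item[(iii)] For $l=1,\dots,L$, let $(x_{l},y_{l},\Theta_{l})$ be a $\Zh$-step with gap $u_{l}$, contained in a separable subalgebra $D_{l}\subset C$. After passing to a suitable subsequence in each $D_{l}$, the $D_{l}$ commute with one another and there is a $\Zh$-step $(x,y,\Theta)$ with
\[
y=\prod_{l}y_{l},\qquad1-u=\prod_{l}(1-u_{l}),\qquad\Theta(\Zh)\subset C^{*}\Big(\bigcup_{l}\Theta_{l}(\Zh)\Big).
\]
We call it the product of the given $\Zh$-steps. The empty product is $(0,1,0)$.
\end{enumerate}
\end{stmt}

\begin{nproof}
For (i) take $g=1$ and $T=0$. For (ii), note that elements of $\Col(\Gh,\delta)$ commute with $\Gh$ up to $(n+3)\delta$, and that
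\[
\kappa xg+(y+(1-\kappa)x)T=x(\kappa g+(1-\kappa)T)+yT .
\]

For (iii), consider two steps $(x,y)$ and $(x',y')$. Choose positive representatives with $w_{r}':=x_{r}'+y_{r}'\le1$. There are finite sets $\Fh_{i}$ increasing to a dense subset of the unit ball, and $\eps_{i}\to0$, such that $(x_{i},y_{i})$ is an $(\Fh_{i},\eps_{i})$-step for large $i$; let $(\Gh_{i},\delta_{i})$ witness this. Let $r=r(i)$ be so large that $(x_{r}',y_{r}')$ is a $(\Gh_{i},\delta_{i}/2)$-step and $w_{r}'$ commutes with $\Gh_{i}$ up to $\delta_{i}/2$. We have
\[
(x_{i}w_{r}'+y_{i}x_{r}')g+y_{i}y_{r}'T=x_{i}(w_{r}'g)+y_{i}(x_{r}'g+y_{r}'T).
\]
Let $g,T$ be as in \ref{step} for a sufficiently large $\Gh$ and a sufficiently small $\delta$. Then the two brackets on the right are as close as we wish to the positive contractions
\[
g'':=w_{r}'^{1/2}gw_{r}'^{1/2},\qquad T'':=x_{r}'^{1/2}gx_{r}'^{1/2}+y_{r}'^{1/2}Ty_{r}'^{1/2},
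\]
the element $g''$ commutes with $\Gh_{i}$ up to less than $\delta_{i}$, and $T''\in\Col(\Gh_{i},\delta_{i})$. So the left hand side lies in $\Col(\Fh_{i},2\eps_{i})$.

By increasing $r(i)$ we may also make any two given separable subalgebras of $C$ commute. After passing to the subsequence $r(i)$ in the second step, $(xw'+yx',yy')$ is thus a step, and the sum of its entries is $(x+y)(x'+y')$. Now use induction on $L$, and obtain $\Theta$ from Lemma~\ref{glue}.
\end{nproof}

\bn
\label{chart}
By a \emph{chart} we mean a unital $*$-homomorphism $\pi:A\to\Mh(J)$ with $J\subset\pi(A)$, where $J=\Ch(X)\otimes\Kh(\Hh)$, $\Hh$ is separable, and $X$ is compact metrizable with $\dim X\le n$. For $\xi\in X$ we write $\pi_{\xi}$ for the corresponding irreducible representation of $A$ on $\Hh$.

Whenever $X=X(b,\eta)$ is nonempty, there is a chart over $X$ with $\pi(b)\in J$ such that the $\pi_{\xi}$ are the representations belonging to the points of $X(b,\eta)$. Indeed, if $b\notin A_{0}\otimes\Kh$, then $b$ has infinite rank in every irreducible representation except the canonical character of $A$, and we take this character. Otherwise, divide $A_{0}\otimes\Kh$ by the ideal generated by the kernel of $\her(b)\to\Ch(X)$. The image of $\her(b)$ is a hereditary copy of $\Ch(X)$. The ideal $J$ which it generates is stable, so $J\cong\Ch(X)\otimes\Kh$ by Brown's theorem \cite{Br}, and we let $A$ act on $J$ by multiplication.

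\bn
\label{local}
\begin{stmt}{Lemma}
Let $\pi:A\to\Mh(J)$ be a chart. Let $\Fh\subset A$ and $\Eh\subset\Zh$ be finite sets containing the units, $e$ a finite rank projection on $\Hh$, and $\delta>0$. Then there are commuting positive contractions $x_{0},u_{0}\in J$, elements $s_{1},s_{2}\in J$, a c.p.c.\ map $\theta:\Zh\to J$ with $\theta(1)=u_{0}$, and c.p.c.\ order zero maps $\varphi_{0},\dots,\varphi_{n}$ from finite-dimensional algebras $F_{j}$ to $J$, such that the following hold for $a\in\pi(\Fh)$ and $z,z'\in\Eh$.
\begin{enumerate}
\item[(i)] $x_{0}e=e$, $[x_{0},\varphi_{j}(F_{j})]=0$, $[u_{0},\varphi_{j}(1)]=0$ and $(1-u_{0})\sum_{j}\varphi_{j}(1)=(1-u_{0})x_{0}$.
\item[(ii)] The elements $[x_{0},a]$, $[\theta(z),a]$, $[s_{k},a]$, $[x_{0},\theta(z)]$, $\theta(z)\theta(z')-u_{0}\theta(zz')$, $s_{k}^{*}s_{k}-u_{0}$, $s_{1}^{*}s_{2}$ and $u_{0}s_{k}$ have norm less than $\delta$.
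\item[(iii)] For $b=(1-u_{0})a$ and each $j$ there is a contraction $\hat b\in F_{j}$ such that $b\varphi_{j}(1)$ and $\varphi_{j}(1)b$ are within $\delta$ of $\varphi_{j}(\hat b)$.
\end{enumerate}
\end{stmt}

\begin{nproof}
Set $\gamma:=\delta/(2(n+2)^{2})$.

\emph{A single point.} Let $\xi\in X$ and let $e'$ be a finite rank projection. We claim that there are commuting finite rank positive contractions $d,\beta$, finite rank contractions $s_{1},s_{2}$, and a c.p.c.\ map $\theta:\Zh\to\her(\beta)$ with $\theta(1)=\beta$, such that
\begin{equation}
\label{nested}
(1-\beta)d(1-d)=0,\qquad de'=e',\qquad\beta e'=0,\qquad\|e's_{k}\|<\gamma,
\end{equation}
and such that (ii) holds with $d,\beta,\pi_{\xi},\gamma$ in place of $x_{0},u_{0},\pi,\delta$.

If $\Hh$ is finite-dimensional, let $d=1$ and let everything else be zero. Otherwise put $B:=\pi_{\xi}(A)$, and let $\rho:B\to B$ be the quotient map onto $B/\Kh(\Hh)$ followed by a unital c.p.\ splitting. Apply \ref{cited}(iv) to $\rho\oplus\rho$, and let $V_{r,1},V_{r,2}$ be the components of $V_{r}$. They are isometries with orthogonal ranges. For $b\in B$, the operators $[b,V_{r,k}]^{*}[b,V_{r,k}]$ are compact and converge to the compact operator
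\[
\Delta(b):=\rho(b^{*}b)-\rho(b)^{*}b-b^{*}\rho(b)+b^{*}b .
\]
For compact $b$ we have $\|bV_{r,k}\|\to0$.

In particular, the relative commutant of $B/\Kh(\Hh)$ in the Calkin algebra is properly infinite. So it contains $\mathcal O_{\infty}$, and hence $\Zh$, unitally. Let $\vartheta:\Zh\to\Bh(\Hh)$ be a unital c.p.\ lift of such an embedding. Choose an approximate unit for $\Kh(\Hh)$ which is quasicentral for $B$ and $\vartheta(\Zh)$, and which consists of finite rank positive contractions, each acting as a unit on $e'$ and on its predecessors. Take three consecutive terms $e_{1},e_{2},e_{3}$ sufficiently far out, then take $r$ sufficiently large, and set
\[
d:=e_{2},\qquad\beta:=e_{3}-e_{1},\qquad\theta:=\beta^{1/2}\vartheta(\,\cdot\,)\beta^{1/2},\qquad s_{k}:=V_{r,k}\beta^{1/2}.
\]
The claim follows, because $\beta^{1/2}$ almost annihilates the finitely many compact operators $\Delta(a)$, $[\vartheta(z),a]$ and $\vartheta(z)\vartheta(z')-\vartheta(zz')$ with $a\in\pi_{\xi}(\Fh)$ and $z,z'\in\Eh$. Since $d$, $\theta(z)$ and $s_{k}$ are compact, the same data work for all points in a neighbourhood $O_{\xi}$ of $\xi$.

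\emph{Patching.} We construct closed sets $X=X_{0}\supset X_{1}\supset\dots\supset X_{n+1}=\emptyset$ with $\dim X_{j}\le n-j$. Given $X_{j}$, let $e'\ge e$ be a finite rank projection which is a unit for all operators selected in earlier rounds, and apply the claim with this $e'$ at each $\xi\in X_{j}$. Cover $X_{j}$ by finitely many open subsets of $X$, each contained in some $O_{\xi}$, whose boundaries meet $X_{j}$ in dimension at most $n-j-1$. Remove from each of these sets the closures of the preceding ones. This gives a disjoint family of open sets, and we let $X_{j+1}$ be the part of $X_{j}$ which it does not cover.

We obtain a finite open cover $(U_{\mu})$ of $X$ consisting of $n+1$ disjoint families, with data $d_{\mu},\beta_{\mu},\theta_{\mu},s_{\mu,k}$ which work on $U_{\mu}$. Let $(f_{\mu})$ be a partition of unity with $\supp f_{\mu}\subset U_{\mu}$. Let $f_{\mu}':X\to[0,1]$ be continuous, supported in $U_{\mu}$, and equal to $1$ near $\supp f_{\mu}$. Set
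\[
x_{0}:=\sum f_{\mu}d_{\mu},\quad u_{0}:=\sum f_{\mu}'\beta_{\mu},\quad\theta:=\sum f_{\mu}'\theta_{\mu},\quad s_{k}:=\sum(f_{\mu}')^{1/2}s_{\mu,k}.
\]
At any point at most one index from each round contributes. By \eqref{nested}, $d_{\mu}$ is a unit for the operators from earlier rounds, $\beta_{\mu}$ is orthogonal to them, and the range of $s_{\mu,k}$ is orthogonal to them up to $\gamma$. Hence $x_{0}$ and $u_{0}$ are commuting positive contractions, $x_{0}e=e$, and the norms in (ii) are at most $(n+1)^{2}\gamma<\delta$.

\emph{The order zero maps.} Put $w:=1-u_{0}$ and fix $\xi\in X$. List the indices $\mu$ with $\xi\in\supp f_{\mu}$ as $\mu_{1},\dots,\mu_{r}$, in the order of their rounds, and write $d_{l}:=d_{\mu_{l}}$ and $d_{0}:=0$. Let $P_{l}$ be the spectral projection of $d_{l}-d_{l-1}$ for the eigenvalue $1$. The $P_{l}$ are mutually orthogonal; set
\[
P:=\sum_{l}P_{l},\qquad F_{\xi}:=\bigoplus_{l}\Bh(P_{l}\Hh).
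\]
Let $W_{\xi}$ be a neighbourhood of $\xi$ on which each $f'_{\mu_{l}}$ equals $1$ and all $f_{\mu}$ other than the $f_{\mu_l}$ vanish. For $\xi'\in W_{\xi}$, the operator $x_{0}(\xi')$ is scalar on each $P_{l}\Hh$, while $w(\xi')$ commutes with $d_{l}$ and annihilates $d_{l}(1-d_{l})$. Therefore
\begin{equation}
\label{blocks}
w(\xi')P_{l}=w(\xi')(d_{l}-d_{l-1}),\qquad w(\xi')x_{0}(\xi')P=w(\xi')x_{0}(\xi').
\end{equation}
For $b=wa$ as in (iii), the first equation gives $\|[b(\xi),P_{l}]\|\le(2n+4)\gamma$. So $b(\xi)P$ and $Pb(\xi)$ are at distance less than $\delta$ from the contraction $\hat b_{\xi}:=\sum_{l}P_{l}b(\xi)P_{l}\in F_{\xi}$. After shrinking $W_{\xi}$, the same is true of $b(\xi')P$ and $Pb(\xi')$ for all $\xi'\in W_{\xi}$.

Since $\dim X\le n$, there is a finite open cover of $X$ consisting of $n+1$ disjoint families $\mathcal V_{0},\dots,\mathcal V_{n}$, each member $V$ of which lies in some $W_{\xi(V)}$. With a subordinate partition of unity $(g_{V})$, put
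\[
F_{j}:=\bigoplus_{V\in\mathcal V_{j}}F_{\xi(V)},\qquad\varphi_{j}((c_{V})_{V}):=\sum_{V\in\mathcal V_{j}}g_{V}x_{0}c_{V}.
\]
These maps are c.p.c.\ order zero. Now (i) follows from \eqref{blocks} and the sentence preceding it, and (iii) holds with $\hat b=(\hat b_{\xi(V)})_{V}$.
\end{nproof}

\bn
\label{chart-step}
\begin{stmt}{Proposition}
For every chart $\pi:A\to\Mh(J)$ there are a $\Zh$-step $(x,y,\Theta)$ with gap $u$ and elements $s_{1},s_{2}\in C$ such that $\|\pi(y_{i})q\|\to0$ for all $q\in J$, and
\begin{equation}
\label{copies}
s_{1}^{*}s_{1}=s_{2}^{*}s_{2}=u,\qquad s_{1}^{*}s_{2}=0,\qquad us_{1}=us_{2}=0 .
\end{equation}
\end{stmt}

\begin{nproof}
Fix $\Fh,\Eh,e$ and $\delta<1$, and apply Lemma~\ref{local}. A quasicentral approximate unit for $\ker\pi$ represents an element $v\in C$, and there is a $*$-homomorphism
\[
\Gamma:\Ch_{0}([0,1))\otimes\pi(A)\to A_{\infty},\qquad\Gamma(f\otimes\pi(a))=f(v)a .
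\]
Choose positive contractions $\alpha,\alpha'\in\Ch_{0}([0,1))$ with $\alpha(0)=1$ and $\alpha'\alpha=\alpha$, and set
\begin{gather*}
\bar x:=\Gamma(\alpha\otimes x_{0}),\qquad\bar\varphi_{j}:=\Gamma(\alpha\otimes\varphi_{j}(\,\cdot\,)),\\
\bar u:=\Gamma(\alpha'\otimes u_{0}),\qquad\bar\theta:=\Gamma(\alpha'\otimes\theta(\,\cdot\,)),\qquad\bar s_{k}:=\Gamma(\alpha'^{1/2}\otimes s_{k}).
\end{gather*}
Apart from the relation $x_{0}e=e$, these satisfy \ref{local}(i)--(iii) for $a\in\Fh$. Put $x:=(1-\bar u)\bar x$ and $y:=(1-\bar u)(1-\bar x)$. Then $\pi(y_{i})e\to(1-u_{0})(1-x_{0})e=0$.

We claim that $(x_{i},y_{i})$ is an $(\Fh,8\delta^{1/3})$-step for all large $i$. If not, we may assume after passing to a subsequence that this fails for every $i$. Let $S\subset A_{\infty}$ be the separable $C^{*}$-algebra generated by $A$, $\bar x$, $\bar u$ and the $\bar\varphi_{j}(F_{j})$. At the index $i$, test the definition with tolerance $1/i$ on representatives of the first $i$ terms of a dense sequence in the unit ball of $S$. We obtain positive contractions $g_{i},T_{i}$ with
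\begin{equation}
\label{bad}
x_{i}g_{i}+y_{i}T_{i}\notin\Col(\Fh,8\delta^{1/3}),
\end{equation}
such that $g\in S'$ and $T=T^{(0)}+\dots+T^{(n)}$, where $T^{(j)}\in S'$ is positive and $T^{(j)}S$ lies in a patch. The elements
\[
k_{j}:=\big(\bar\varphi_{j}(1)g+(1-\bar x)T^{(j)}\big)(1-\bar u)
\]
are positive, their sum is $xg+yT$, and $\|[k_{j},a]\|\le5\delta$ for $a\in\Fh$. Apply Lemma~\ref{merge} to $\bar\varphi_{j}$ and $T^{(j)}$, with $1-\bar x$ in place of $y$ and $b=(1-\bar u)a$. It shows that $k_{j}\Fh$ is within $7\delta^{1/3}$ of a patch. This contradicts \eqref{bad} for large $i$.

Now let $\Fh$ and $\Eh$ increase to dense subsets of the unit balls, let $e$ increase to $1$ and $\delta$ decrease to $0$, and form a diagonal sequence as in \ref{step}. In the limit the estimates of \ref{local}(ii) become identities, which proves the proposition.
\end{nproof}

\section{The main result}
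\label{main-section}

We now choose steps whose uncoloured part is increasingly noncommutative, until it supports an order zero map from $\Zh$.

\bn
\begin{plain}{Notation}
Given irreducible representations $\pi_{i}$ of $A$ and a free ultrafilter $\omega$ on $\mathbb N$, the algebra $A_{\infty}$ acts on the ultraproduct of the underlying Hilbert spaces. We call such a representation $\Pi$ a \emph{limit representation}.

For an integer $K\ge2$ we use the functions $f_{r}(\lambda):=(1-|K\lambda-r|)_{+}$ on $[0,1]$, where $r=2,\dots,K$. They vanish on $[0,1/K]$, distinct ones with indices of the same parity are orthogonal, and
\begin{equation}
\label{tents}
\sum_{r}f_{r}(\lambda)^{2}\ge\frac{\lambda}{2}-\frac1K .
\end{equation}
We also set $\nu_{\eps}(\lambda):=(1-\lambda/\eps)_{+}$ and $M:=16(m+1)^{3}$.
\end{plain}

\bn
\label{multiplicity}
Finite nuclear dimension enters through the next lemma. It is essential that $M$ does not depend on $\Fh$ and $\eps$.

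\smallskip
\begin{stmt}{Lemma}
For every finite $\Fh\subset A$ and $\eps>0$ there are a finite set $\Bh\subset A_{+}$ and $0<\eta<1/4$ with the following property. Let $c,d\in C$ be commuting positive contractions such that, for all $b\in\Bh$ and all limit representations $\Pi$,
\begin{equation}
\label{rank}
\Pi((bc-\eta)_{+})\mbox{ has rank one}\quad\Longrightarrow\quad\Pi(d\,(bc-3\eta)_{+})=0 .
\end{equation}
Then there is an $M$-tuple $t$ of contractions in $\her(c)\subset A_{\infty}$ with
\[
\|t_{p}^{2}\|\le\eps,\qquad\|[t_{p},a]\|\le\eps\ \mbox{ for }a\in\Fh,\qquad c^{2}d\le M\,Q(t)+\eps .
\]
\end{stmt}

\begin{nproof}
Let $K\ge5$ be large, depending only on $m$ and $\eps$, and put $\eta:=1/K$. Take $F_{j},\psi_{j},\varphi_{j},k_{j}$ from \ref{basic}(i) for $(\Fh,\eta)$, and let $e^{\lambda}_{kl}$ be matrix units for $F_{j}$. Let $\Bh$ consist of the elements $f_{r}(\varphi_{j}(e_{11}^{\lambda}))$, for all $j$, $\lambda$ and $r$.

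Let $c,d$ be as in the statement and fix $b=f_{r}(\varphi_{j}(e_{11}^{\lambda}))$. Represent $c,d$ by positive contractions, and $g:=(bc-\eta)_{+}$ by $g_{i}:=(b^{1/2}c_{i}b^{1/2}-\eta)_{+}$. For large $i$, every character $\chi$ of $\her(g_{i})$ satisfies $\chi(g_{i}d_{i}g_{i})<\eta$. Otherwise we could extend such characters to irreducible representations of $A$ and obtain a limit representation in which $g$ has rank one and $\|\Pi(gdg)\|\ge\eta$. But by \eqref{rank}, either $\Pi(gdg)=0$ or $\|\Pi(g)\|\le2\eta$, and $4\eta^{2}<\eta$.

Thus, for large $i$, the element $(g_{i}d_{i}g_{i}-\eta)_{+}$ lies in the commutator ideal of $\her(g_{i})$. This ideal has no characters and has nuclear dimension at most $m$. So \ref{basic}(ii) yields a $(2m+2)$-tuple $t^{b}$ of square-zero contractions in $\her(bc)\subset A_{\infty}$ with $gdg\le Q(t^{b})+\eta$, whence
\begin{equation}
\label{corner}
b^{2}c^{2}d\le Q(t^{b})+3\eta .
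\end{equation}

Let $f\in\Ch_{0}((0,1])$ be positive and equal to $1$ on $[1/K,1]$. With $v_{k}:=f(\varphi_{j})(e^{\lambda}_{k1})\in A$, the formula $\iota_{b}(a):=\sum_{k}v_{k}av_{k}^{*}$ defines a $*$-homomorphism between hereditary subalgebras of $A_{\infty}$,
\[
\iota_{b}:\her(b)\to\her(f_{r}(\varphi_{j}(1_{\lambda}))),
\]
where $1_{\lambda}=\sum_{k}e^{\lambda}_{kk}$. Its image commutes with $f(\varphi_{j})(F_{j})$, and $\varphi_{j}(1)$ acts on its codomain as the scalar $r/K$, up to $\eta$. Since $c$ and $d$ commute with $A$, it maps $\her(bc)$ into $\her(c)$, and $b^{2}c^{2}d$ to $f_{r}(\varphi_{j}(1_{\lambda}))^{2}c^{2}d$.

For fixed $j$ and fixed parity of $r$, the codomains of the $\iota_{b}$ are mutually orthogonal and invariant under multiplication by $\varphi_{j}(F_{j})$. Add up the corresponding tuples $\iota_{b}(t^{b})$ entry by entry, and concatenate the results for the two parities. We obtain a $(4m+4)$-tuple $\tau^{(j)}$ of square-zero contractions in $\her(c)$ with
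\[
\|[\tau^{(j)}_{p},\varphi_{j}(z)]\|\le2\eta\|z\|\quad\mbox{for }z\in F_{j},\qquad\tfrac12\varphi_{j}(1)c^{2}d\le Q(\tau^{(j)})+7\eta ,
\]
the latter by \eqref{corner} and \eqref{tents}.

Let $t$ consist of all $k_{j}\tau_{p}^{(j)}$, padded with zeros. For $\tau=\tau_{p}^{(j)}$ and $a\in\Fh$ we have $\|(k_{j}\tau)^{2}\|\le2\eta$, and
\[
ak_{j}\tau\approx\varphi_{j}\psi_{j}(a)\tau\approx\tau\varphi_{j}\psi_{j}(a)\approx\tau k_{j}a\approx k_{j}\tau a
\]
with total error at most $6\eta$. Multiply the inequality for $Q(\tau^{(j)})$ by $k_{j}$ on both sides, use $\varphi_{j}(1)\ge k_{j}$, and sum over $j$. This gives
\[
\tfrac12\Big(\sum_{j}k_{j}^{3}\Big)c^{2}d\le Q(t)+(m+1)(16m+23)\eta .
\]
Since $\sum_{j}k_{j}\ge1/2$, every state is at least $1/(2m+2)$ on some $k_{j}$, so $\sum_{j}k_{j}^{3}\ge(2m+2)^{-3}$. The assertion follows if $K$ is large enough.
\end{nproof}

\bn
\label{limit}
We say that a finite tuple $t$ of square-zero contractions in $C$ \emph{covers} a $\Zh$-step $(x,y,\Theta)$ if it commutes with $\Theta(\Zh)$ and $y\le N\,Q(t)$ for some $N>0$.

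\smallskip
\begin{stmt}{Lemma}
Let $N\in\mathbb N$. Suppose that for every $(\Fh,\eps)$ there are a $\Zh$-step $(x,y,\Theta)$ with gap $u$ and an $N$-tuple $t$ of contractions in $\her(\nu_{\eps}(u))\subset A_{\infty}$ with
\[
\|t_{p}^{2}\|\le\eps,\qquad\|[t_{p},a]\|\le\eps\ \mbox{ for }a\in\Fh,\qquad\nu_{\eps}(u)^{2}y\le N(Q(t)+\eps).
\]
Then some $\Zh$-step is covered by a tuple. If one can also achieve $\|[t_{p},y]\|\le2\eps$, then some $\Zh$-step $(x,y,\Theta)$ is covered by a tuple commuting with $y$.
\end{stmt}

\begin{nproof}
By \ref{basic}(ii) there is a $4$-tuple $z$ of square-zero contractions in $\Zh$ with $Q(z)\ge1/2$. Given the data for $(\Fh,\eps)$, identify the domain of $\Theta$ with $\Zh\otimes\Zh$ and set
\[
f:=(1-\nu_{\eps}^{2})^{1/2},\qquad t_{p}':=f(\Theta)(z_{p}\otimes1),\qquad\Theta':=\Theta(1\otimes\,\cdot\,).
\]
Then $(x,y,\Theta')$ is a $\Zh$-step. The $t_{p}'$ are square-zero contractions in $C$ which commute with $y$ and $\Theta'(\Zh)$, and $1-\nu_{\eps}(u)^{2}\le2Q(t')$. Hence
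\[
y\le N\,Q(t)+2Q(t')+N\eps .
\]
Since $\|ut_{p}\|,\|t_{p}u\|\le\eps$, each $t_{p}$ commutes up to $2\eps$ with the image under $\Theta'$ of the unit ball of $\Zh$. A diagonal argument, applied to $(x,y,\Theta')$ and the concatenation of $t$ and $t'$, gives both statements.
\end{nproof}

\bn
\label{first}
\begin{stmt}{Proposition}
There is a $\Zh$-step which is covered by a tuple.
\end{stmt}

\begin{nproof}
Given $(\Fh,\eps)$, take $\Bh$ and $\eta$ from Lemma~\ref{multiplicity}. For each $b\in\Bh$ with $X((b-2\eta)_{+},\eta)\ne\emptyset$, apply Proposition~\ref{chart-step} to the chart constructed in \ref{chart}. This yields $\Zh$-steps $(x_{l},y_{l},\Theta_{l})$ with gaps $u_{l}$ and elements $s_{l,1},s_{l,2}$, for $l=1,\dots,L$. By \ref{operations}(iii) we may assume that the data for different $l$ generate commuting algebras, and form the product $(x,y,\Theta)$, with gap $u$. By Lemmas~\ref{multiplicity} and \ref{limit}, it suffices to verify \eqref{rank} for $c:=\nu_{\eps}(u)$ and $d:=y$.

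So let $b\in\Bh$, and let $\Pi$ be a limit representation in which $(bc-\eta)_{+}$ has rank one. Let $\Hh_{\eta}$ be the spectral subspace of $\Pi(b)$ for $(\eta,1]$; it is invariant under $\Pi(C)$. We claim that all $\Pi(u_{l})$ vanish on $\Hh_{\eta}$. If not, there are $\zeta\in\Hh_{\eta}$ and a nonempty set $R$ of indices with $\Pi(\prod_{l\in R}u_{l})\zeta\ne0$; take $R$ maximal. By \eqref{copies}, the vectors
\[
\zeta_{k}:=\Pi\Big(\prod_{l\in R}s_{l,k}\Big)\zeta\in\Hh_{\eta},\qquad k=1,2,
\]
are nonzero and orthogonal. They are annihilated by every $\Pi(u_{l})$: for $l\in R$ by \eqref{copies}, and for $l\notin R$ by maximality. On $\Hh_{\eta}\cap\ker\Pi(u)$ the operator $\Pi((bc-\eta)_{+})$ agrees with $\Pi((b-\eta)_{+})$, so it is injective there. Thus its rank is at least two, a contradiction.

It follows that $\Pi((b-\eta)_{+})=\Pi((bc-\eta)_{+})$ has rank one. We may assume $\|\Pi(b)\|>3\eta$, since otherwise there is nothing to prove. Put $b':=(b-2\eta)_{+}$, and let $\pi_{i}$ and $\omega$ define $\Pi$. For $\omega$-almost all $i$, the operator $\pi_{i}(b')$ has rank one and norm at least $\eta$, so $\pi_{i}$ belongs to $X(b',\eta)$. If $\pi$ is the chart over this set and $l$ is its index, then
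\[
\|\Pi(y_{l}b')\|\le\lim_{i}\|\pi((y_{l})_{i})\pi(b')\|=0 .
\]
Hence $\Pi(yb')=0$, and \eqref{rank} holds.
\end{nproof}

\bn
\label{second}
The tuple just constructed need not commute with $y$. To repair this, we weaken the step and take a long product. The resulting element $y$ has no isolated simple eigenvalues in the relevant range, so Lemma~\ref{multiplicity} can be applied once more, this time to each spectral slice of $y$.

\smallskip
\begin{stmt}{Proposition}
There is a $\Zh$-step $(x,y,\Theta)$ which is covered by a tuple commuting with $y$.
\end{stmt}

\begin{nproof}
Fix a $\Zh$-step and a covering tuple as in Proposition~\ref{first}. Let $N$ bound both the length of the tuple and the constant in the definition of covering. Given $(\Fh,\eps)$, take $\Bh$ and $\eta$ from Lemma~\ref{multiplicity}, and let $f_{2},\dots,f_{K}$ be the functions associated with some $K\ge\max(2,1/\eps)$. Let $f$ be a continuous function which is $0$ on $[0,\eta]$ and $1$ on $[3\eta,1]$.

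By polynomial approximation there is $0<\kappa<1$ with the following property: if $a_{1},a_{2}$ are commuting positive contractions and $v$ is a contraction with $[v,a_{1}]=0$ and $\|[v,a_{2}]\|\le2\kappa$, then
\begin{equation}
\label{kappa}
\|[v,f(a_{1}f_{r}(a_{2}))]\|\le\delta:=\frac{1}{3N}\qquad\mbox{for }r=2,\dots,K .
\end{equation}
Choose $L$ with $(1-\kappa/2)^{L}<1/K$. By \ref{operations}(ii) and (iii) there are $L$ commuting copies $(x_{l},y_{l},\Theta_{l})$, $t^{(l)}$ of the fixed data, with gaps $u_{l}$, and a $\Zh$-step $(x,y,\Theta)$ with
\[
y=\prod_{l}(1-u_{l}-\kappa x_{l}),\qquad1-u=\prod_{l}(1-u_{l}).
\]
Every $t^{(l)}_{p}$ commutes with $u$, and $\|[t_{p}^{(l)},y]\|\le2\kappa$.

We verify \eqref{rank} for $c=c_{r}:=\nu_{\eps}(u)f_{r}(y)$ and $d=1$. Suppose it fails for some $b$ and $\Pi$. Then $\Pi(f(bc_{r}))$ is the projection onto the span of a unit vector $\zeta$. This projection commutes with the images of all $x_{l},y_{l},u_{l}$, so $\zeta$ is an eigenvector for each of them. The eigenvalue of $y$ exceeds $1/K$, because $\Pi(f_{r}(y))\zeta\neq0$. On the other hand,
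\[
1-u_{l}-\kappa x_{l}\le1-\kappa(1-y_{l}).
\]
By the choice of $L$, there is thus an $l$ with $\langle\Pi(y_{l})\zeta,\zeta\rangle>1/2$.

Let $v=\Pi(t_{p}^{(l)})$ and $\alpha=\langle v\zeta,\zeta\rangle$. By \eqref{kappa}, with $a_{1}=b\nu_{\eps}(u)$ and $a_{2}=y$, the components of $v\zeta$ and $v^{*}\zeta$ orthogonal to $\zeta$ have norm at most $\delta$. From $\langle v\zeta,v^{*}\zeta\rangle=\langle v^{2}\zeta,\zeta\rangle=0$ we get $|\alpha|\le\delta$, so $\|v\zeta\|^{2}+\|v^{*}\zeta\|^{2}\le4\delta^{2}$. Therefore
\[
\tfrac12<N\langle\Pi(Q(t^{(l)}))\zeta,\zeta\rangle\le4N^{2}\delta^{2}=\tfrac49,
\]
which is absurd.

Lemma~\ref{multiplicity} now provides an $M$-tuple in $\her(c_{r})$ for each $r$. For $r$ of fixed parity these hereditary subalgebras are mutually orthogonal. They are invariant under multiplication by $A$ and by $y$, and $y$ acts on $\her(c_{r})$ as the scalar $r/K$, up to $1/K$. Add up the tuples for each parity and concatenate the two sums. We obtain a $2M$-tuple $t$ of contractions in $\her(\nu_{\eps}(u))$ with $\|t_{p}^{2}\|\le\eps$, $\|[t_{p},a]\|\le\eps$ for $a\in\Fh$, $\|[t_{p},y]\|\le2\eps$, and $\sum_{r}c_{r}^{2}\le MQ(t)+2\eps$. By \eqref{tents},
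\[
\nu_{\eps}(u)^{2}y\le2M\,Q(t)+6\eps ,
\]
so Lemma~\ref{limit} applies with the constant $2M$.
\end{nproof}

\bn
\label{decomposition}
\begin{stmt}{Proposition}
There are $k_{0},\dots,k_{n}\in C_{+}$ and a c.p.c.\ order zero map $\Xi:\Zh\to C$ such that each $k_{j}A$ lies in a patch and
\[
k_{0}+\dots+k_{n}+\Xi(1)=1 .
\]
\end{stmt}

\begin{nproof}
Fix a $\Zh$-step, a tuple $t$ and a constant $N\ge1$ as provided by Proposition~\ref{second}, and let $0<\eps<1$. Let $U$ be the universal unital $C^{*}$-algebra generated by a tuple $v$ of square-zero contractions, of the same length as $t$, subject to $Q(v)\ge\eps/N$. Then $U$ has no characters. Let $U_{L}$ be the maximal tensor product of $L$ copies of $U$. The central sequence algebra of $\varinjlim U_{L}$ contains a unital image of $U$, so $\varinjlim U_{L}$ is $\Zh$-stable by \ref{cited}(ii). Hence $\Zh$ embeds unitally into $\prod U_{L}/\bigoplus U_{L}$, and there are asymptotically multiplicative unital c.p.\ maps $\gamma_{L}:\Zh\to U_{L}$.

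Take $L$ commuting copies $(x_{l},y_{l},\Theta_{l})$, $t^{(l)}$ of the fixed data, with product $(x,y,\Theta)$. The unital $C^{*}$-algebra $D\subset C$ generated by the $y_{l}$ and the $t^{(l)}$ commutes with $\Theta(\Zh)$, and $y$ is central in $D$. Let $D_{\eps}$ be the quotient of $D$ by the ideal generated by $(\eps-y)_{+}$. In $D_{\eps}$ we have $NQ(t^{(l)})\ge y_{l}\ge y\ge\eps$, so the tuples $t^{(l)}$ define a unital $*$-homomorphism $U_{L}\to D_{\eps}$. Multiplication by $(y-\eps)_{+}$ induces a c.p.c.\ order zero map $D_{\eps}\to D$. The composition
\[
\Lambda:\Zh\stackrel{\gamma_{L}}{\longrightarrow}U_{L}\longrightarrow D_{\eps}\longrightarrow D
\]
is c.p.c., satisfies $\|\Lambda(1)-y\|\le\eps$, and
\[
\|\Lambda(z)\Lambda(z')-\Lambda(1)\Lambda(zz')\|\le\|\gamma_{L}(z)\gamma_{L}(z')-\gamma_{L}(zz')\| .
\]

Let $\eps\to0$, choosing $L$ large for each $\eps$. A diagonal argument gives a $\Zh$-step $(x,y,\Theta)$ and a c.p.c.\ order zero map $\Lambda:\Zh\to C\cap\Theta(\Zh)'$ with $\Lambda(1)=y$. By Lemma~\ref{glue} there is a c.p.c.\ order zero map $\Xi:\Zh\to C$ with $\Xi(1)=\Lambda(1)+\Theta(1)=1-x$. Finally, decompose $x$ by \ref{operations}(i).
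\end{nproof}

\bn
\label{main}
We can now compare the two dimensions.

\smallskip
\begin{stmt}{Theorem}
Let $A_{0}$ be a separable $C^{*}$-algebra of finite nuclear dimension. Then
\[
\da A_{0}\le\dn A_{0}\le\da A_{0}+2 .
\]
\end{stmt}

\begin{nproof}
Only the second inequality needs proof. If $\da A_{0}=-1$, then $\El(A_{0})=\emptyset$, so $A_{0}$ has no nonzero elementary subquotients and \ref{cited}(i) applies. Otherwise let $A$ be as in \ref{standing}. Then $n=\da A_{0}$ and $\dn A_{0}\le\dn A$, so it suffices to show $\dn A\le n+2$.

Take $k_{j}$ and $\Xi$ from Proposition~\ref{decomposition}. By \ref{patch}, each map $a\mapsto k_{j}a$ is represented by a sequence of compositions $A\to F_{i}^{(j)}\to A$, with $F_{i}^{(j)}$ finite-dimensional, the first map c.p.c.\ and the second c.p.c.\ order zero.

Since $\Xi(\Zh)$ commutes with $A$, there is a c.p.c.\ order zero map $\Omega:A\otimes\Zh\to A_{\infty}$ with $\Omega(a\otimes z)=a\Xi(z)$. Given $\Fh$ and $\eps$, use \ref{cited}(i) to approximate $\Fh\otimes1$ within $\eps$ by maps $A\otimes\Zh\to F'\oplus F''\to A\otimes\Zh$ with two colours. Compose the two order zero maps with $\Omega$, and lift the results to sequences of c.p.c.\ order zero maps into $A$. We have
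\[
a=k_{0}a+\dots+k_{n}a+\Omega(a\otimes1)\qquad\mbox{for }a\in A .
\]
So at any sufficiently large index $i$ we obtain an approximation of $\Fh$ within $2\eps$ through $F_{i}^{(0)}\oplus\dots\oplus F_{i}^{(n)}\oplus F'\oplus F''$, with $n+3$ colours.
\end{nproof}

\section{Some consequences}
\label{consequences}

Each of the following estimates comes from a bound on $\da$, combined with Theorem~\ref{main}. From now on $A$ is an arbitrary separable $C^{*}$-algebra.

\bn
\begin{stmt}{Corollary}
For every ideal $I\subset A$,
\[
\dn A\le\max(\dn I,\dn A/I)+2 .
\]
More generally, if $(I_{\alpha})$ is a composition series for $A$ of any ordinal length, then
\[
\dn A\le\sup_{\alpha}\dn(I_{\alpha+1}/I_{\alpha})+2 .
\]
\end{stmt}

\begin{nproof}
We may assume that the supremum $d$ is finite. By separability only countably many of the subquotients are nonzero. Their primitive ideal spaces are locally closed and cover $\Prim(A)$, so $\da I_{\alpha}\le\da A\le d$ by Proposition~\ref{ab}. We show $\dn I_{\alpha}\le d+2$ by transfinite induction. At a successor ordinal the nuclear dimension is finite by \eqref{wz-ext}, so Theorem~\ref{main} applies. At a limit ordinal the bound passes to the inductive limit.
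\end{nproof}

\bn
\begin{stmt}{Corollary}
For separable $C^{*}$-algebras $A_{1},\dots,A_{r}$,
\[
\dn(A_{1}\otimes\dots\otimes A_{r})\le\dn A_{1}+\dots+\dn A_{r}+2 .
\]
\end{stmt}

\begin{nproof}
We may assume that all factors have finite nuclear dimension; by \eqref{wz-ten}, so has their tensor product $A$. As the factors are separable and nuclear, $\Prim(A)$ is homeomorphic to $\prod_{l}\Prim(A_{l})$, and every primitive ideal is the kernel of a product $\pi=\pi_{1}\otimes\dots\otimes\pi_{r}$ of irreducible representations \cite[IV.3.4]{Bla}.

If $\ker\pi\in\El(A)$, there is only one irreducible representation with this kernel, up to equivalence, so $\pi(A)$ contains a nonzero compact operator. Slicing it with vector functionals gives a nonzero compact operator in each $\pi_{l}(A_{l})$. Thus $\El(A)\subset\prod_{l}\El(A_{l})$. By \ref{ab}(i), $\El(A)$ is covered by countably many locally closed compact metrizable sets $X_{1}\times\dots\times X_{r}$ with $\dim X_{l}\le\dn A_{l}$. The classical product theorem and \ref{ab}(ii) give $\da A\le\sum_{l}\dn A_{l}$.
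\end{nproof}

\bn
\begin{stmt}{Corollary}
If $Y$ is compact and metrizable and $A$ is a $\Ch(Y)$-algebra with fibres $A_{y}$, then
\[
\dn A\le\dim Y+\sup_{y\in Y}\dn A_{y}+2 .
\]
\end{stmt}

\begin{nproof}
If the right hand side is finite, then so is $\dn A$, by the partition of unity argument of \cite[Lemma~3.1]{Car}. (That lemma is stated for decomposition rank; its proof applies equally to nuclear dimension.) Suppose $\Ch(X)$ is a quotient of a hereditary subalgebra of $A$. It inherits a $\Ch(Y)$-algebra structure, that is, a continuous map $p:X\to Y$, and $\Ch(p^{-1}(y))$ is a quotient of a hereditary subalgebra of $A_{y}$. Hurewicz's theorem on closed maps gives $\dim X\le\dim Y+\sup_{y}\dn A_{y}$.
\end{nproof}

\bn
\begin{stmt}{Corollary}
If $\da A\le1$, for instance if $A$ has stable rank one, then $\dn A\in\{0,1,2,3,\infty\}$. If $\da A\le0$, for instance if $A$ has real rank zero, then $\dn A\in\{0,1,2,\infty\}$.
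\end{stmt}

\begin{nproof}
Both rank conditions pass to hereditary subalgebras and quotients. For $\Ch(X)$ they mean $\dim X\le1$ and $\dim X\le0$, respectively.
\end{nproof}

\bn
One motivation for \cite{WZ09} was the link between order zero maps and Cuntz semigroups. The next result says that the Cuntz semigroup almost determines how many order zero maps are needed to approximate an algebra, provided this number is finite.

\smallskip
\begin{stmt}{Corollary}
Let $A$ and $B$ be separable $C^{*}$-algebras of finite nuclear dimension with $\mathrm{Cu}(A)\cong\mathrm{Cu}(B)$. Then $|\dn A-\dn B|\le2$.
\end{stmt}

\begin{nproof}
$\mathrm{Cu}(A)$ determines the ideal lattice of $A$, hence $\Prim(A)$, as well as the Cuntz semigroups of all subquotients \cite[Section~5.1]{APT}. A primitive ideal $P$ lies in $\El(A)$ iff $A/P$ has a nonzero elementary ideal, that is, an ideal with Cuntz semigroup $\{0,1,2,\dots,\infty\}$. So $\El(A)$ and $\El(B)$ are homeomorphic, and $\da A=\da B$ by \ref{ab}(ii).
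\end{nproof}

\bn
Finally, a word on the constant. The algebra $\Zh$ has abelian dimension $-1$ and nuclear dimension $1$, so the upper bound in Theorem~\ref{main} is attained. However, we know of no algebra with $1\le\da A<\dn A<\infty$. Our two extra colours are those of $A\otimes\Zh$. The argument does not merge them with the others, because the map $\Xi$ of \ref{decomposition} need not commute with the patches containing the $k_{j}A$. Whether $\dn A\le\max(\da A,1)$ holds whenever $\dn A$ is finite remains open.

\end{document}
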